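\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Gin}{\mathfrak{G}}
\newcommand{\sh}{^{\sharp}}
\newcommand{\wt}{\widetilde}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\add}{\operatorname{add}}

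\title[SPs arising from finitely presented groups]{Species with potential arising from finitely presented groups: additive categorifiability is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely presented group and $t\in G$ an element with $t^2=1$. We construct from $(G,t)$ a skew-symmetrizable matrix $B$ that has a reddening sequence and a skew-symmetrizer with entries in $\{1,2\}$. Our main result is that four conditions are equivalent: $B$ is realized by a non-degenerate species with potential (SP); $B$ is categorified by a Hom-finite 2-Calabi-Yau category with a cluster-tilting object, loops being allowed; $B$ has a global unfolding; and $t$ survives in some finite quotient of $G$. Hence no algorithm decides whether a skew-symmetrizable cluster algebra has a non-degenerate SP, an additive categorification of this kind, or an unfolding.

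The same construction attaches to each non-trivial finite group $H$ a matrix that has a non-degenerate realization by fields of prescribed degrees over an uncountable field $\kk$ of characteristic zero if and only if $H$ is a Galois group over $\kk$. The realization problem for species with potential therefore contains the inverse Galois problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{DWZ}, Derksen-Weyman-Zelevinsky proved that over an uncountable field every 2-acyclic quiver has a non-degenerate potential. Much of the representation theory of skew-symmetric cluster algebras rests on this fact. For skew-symmetrizable matrices, quivers have to be replaced by species, and Geuenich--Labardini-Fragoso asked in \cite[Section 2]{GL1} whether a mutation theory can be set up in which every such matrix has a species with a non-degenerate potential.

In \cite{GL2} they studied the matrices that arise from surfaces with orbifold points. For unpunctured surfaces they found that, over the cyclic Galois extensions they consider, the species with a non-degenerate potential are those given by a 1-cocycle on a 2-dimensional complex attached to the triangulation. In this paper we show that this cocycle condition is universal: every finitely presented group is the fundamental group of a 2-complex that controls the realizations of some matrix. Our main result, Theorem \ref{thm:main}, identifies the existence of a realization with the existence of a suitable finite quotient of that group. By a theorem of Slobodskoi \cite{Slo,BW}, it follows that \emph{there is no algorithm that decides whether a skew-symmetrizable matrix has a non-degenerate species with potential}. The same holds for Hom-finite 2-Calabi-Yau categorifications over arbitrary fields, with or without loops, and for global unfoldings.

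We recall what is known about the realization problem. Labardini-Fragoso--Zelevinsky \cite{LZ} treated skew-symmetrizers with pairwise coprime entries, and other classes were treated by Demonet \cite{Dem}, by Bautista--L\'opez-Aguayo \cite{BL}, and in \cite{GL1,GL2}. Geiss-Leclerc-Schr\"oer \cite{GLS} replaced division algebras by local algebras. Recently Fei \cite{Fei} constructed ramified models for all matrices obtained from one vertex by triangular extensions and mutations. In the other direction, \cite[Section 14]{LZ} contains matrices without global unfoldings, and \cite{GL1} contains a matrix without non-degenerate realizations over the cyclic extensions used there. Our result says that sufficient conditions and obstructions of this sort cannot be completed to an effective criterion, even for matrices with a reddening sequence and with skew-symmetrizer entries in $\{1,2\}$.

It is easy to see that mutations impose equations on the bimodules of a species. The difficulty is to impose a prescribed finite system of equations, and to prove that the remaining infinitely many mutation sequences impose no others. We do this with a gluing construction that we call the \emph{amalgam}. The way we read off equations from mutations goes back to \cite[Section 14]{LZ} and \cite[Lemma 11.1]{GL2}. The plan of encoding a group presentation in a realization problem is familiar from other subjects, see for instance Slofstra \cite{Slof}.

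The paper is organized as follows. Section \ref{sec:real} defines the three kinds of realization. In Section \ref{sec:amalgam} we associate an amalgam to any list of factorizations $A=X_1Y_1=\dots=X_rY_r$ of a non-negative matrix. We show that a realization lifts all these factorizations to bimodules, and we state a converse for unfoldings, Theorem \ref{thm:amalgam}. In Section \ref{sec:matrix} we choose factorizations that encode a finitely presented group. Section \ref{sec:exist} produces species with potential and categories from finite quotients of the group, and Section \ref{sec:monodromy} recovers a representation of the group from any realization. In Section \ref{sec:main} we prove the main theorem and the statement on Galois groups. Section \ref{sec:problems} lists some questions. The proof of Theorem \ref{thm:amalgam}, which uses $F$-polynomials and is independent of Sections \ref{sec:matrix}--\ref{sec:problems}, is deferred to Section \ref{sec:proof}.

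\section{Realizations of skew-symmetrizable matrices}\label{sec:real}

Let $B=(b_{ij})$ be an integer matrix such that $DB$ is skew-symmetric, where $D$ is diagonal with positive integer entries $d_i$, called \emph{weights}. We write $[x]_+=\max(x,0)$. Morphisms are composed from left to right. The algebras and bimodules of a species are finite-dimensional over a ground field $\kk$, which acts centrally.

\begin{defi}
A \emph{local species} realizing $B$ consists of local algebras $R_i$ and $R_i$-$R_j$-bimodules $M_{ij}$, for $i\neq j$, such that $M_{ij}$ is free of rank $[b_{ij}]_+$ over $R_i$ and free of rank $[-b_{ji}]_+$ over $R_j$. It is a \emph{species} if every $R_i$ is a division algebra.
\end{defi}

We do not require that $\dim_\kk R_i=d_i$. Over a perfect field, species with potential (SPs) and their mutations were defined by Nguefack \cite{Ngu}, see also \cite{Sod}. The \emph{premutation} at $k$ replaces the bimodules incident to $k$ by their duals, adds $M_{ik}\otimes_{R_k}M_{kj}$ to $M_{ij}$, and adds a Casimir term to the potential. The result splits into a reduced part, which is the mutated SP, and a trivial part, whose bimodules from $i$ to $j$ and from $j$ to $i$ are dual to each other. An SP is \emph{non-degenerate} if all its iterated mutations are 2-acyclic.

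\begin{defi}\label{def:cat}
A \emph{categorification} of $B$ over $\kk$ is a Hom-finite Krull-Schmidt 2-Calabi-Yau triangulated $\kk$-category with a basic cluster-tilting object $T=\bigoplus_iT_i$ that has the following property. Whenever $T'$ and $B'$ are obtained from $T$ and $B$ by the same sequence of mutations, the minimal right and left $\add(T'/T'_k)$-approximations of each summand $T'_k$ have the form
$$
\bigoplus_i (T'_i)^{[b'_{ik}]_+}\longrightarrow T'_k\qquad\text{and}\qquad T'_k\longrightarrow\bigoplus_i (T'_i)^{[-b'_{ik}]_+}.
$$
\end{defi}

Thus we only ask that the exchange triangles reproduce the exchange relations. Cluster structures as in \cite{BIRS} have no loops; here loops are allowed, as in \cite{BMV}.

For a set $J$ of indices, let $\Lambda_J$ be the quotient of $\End(T)$ by the ideal generated by the idempotents $e_i$ with $i\notin J$.

\begin{lemma}\label{lem:local}
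In a categorification of $B$, the algebras $R_i=\Lambda_{\{i\}}$ and the bimodules $M_{ij}=e_i\Lambda_{\{i,j\}}e_j$ form a local species realizing $B$. In particular, for $i\neq j$ the quiver of $\End(T)$ has an arrow $i\to j$ only if $b_{ij}>0$.
\end{lemma}

\begin{proof}
By Iyama-Yoshino reduction \cite[Section 4]{IY}, each $\Lambda_J$ is the endomorphism algebra of a cluster-tilting object in a 2-Calabi-Yau category. By Keller-Reiten \cite{KR}, its injective modules have finite projective dimension, on either side. Over a finite-dimensional local algebra, modules of finite projective dimension are free. Hence each $R_i$ is self-injective.

By Definition \ref{def:cat}, the minimal number of generators of $M_{ij}$ is $[b_{ij}]_+$ over $\End(T_i)$ and $[-b_{ji}]_+$ over $\End(T_j)$. Suppose that $b_{ij}\geq0$. Then $M_{ji}=0$, so $\Lambda=\Lambda_{\{i,j\}}$ is a triangular matrix algebra with diagonal entries $R_i$ and $R_j$. In the exact sequence of left $\Lambda$-modules
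$$
0\to M_{ij}\to\Lambda e_j\to R_j\to0,
$$
the module $R_j\cong\Hom_\kk(e_j\Lambda,\kk)$ is injective. So $M_{ij}$ has finite projective dimension over $\Lambda$, and therefore over $R_i=\Lambda e_i$. Hence it is free over $R_i$. Freeness over $R_j$ is symmetric.
\end{proof}

Now let $\wt B$ be a skew-symmetric integer matrix indexed by a finite set $\Omega=\bigsqcup_i\Omega_i$, with all $\Omega_i$ non-empty. We say that $\wt B$ \emph{covers} $B$ if
$$
\sum_{\beta\in\Omega_j}\wt b_{\alpha\beta}=b_{ij}\qquad\text{for all }i,j\text{ and all }\alpha\in\Omega_i.
$$
It is \emph{coherent at $k$} if each of its blocks $\Omega_i\times\Omega_k$ is entrywise non-negative or entrywise non-positive. In that case the block $\Omega_k\times\Omega_k$ is zero, the mutations at the elements of $\Omega_k$ commute, and their composite takes $\wt B$ to a matrix that covers $\mu_k(B)$. A sequence of such composite mutations is \emph{admissible} if each one is applied to a matrix that is coherent at the index being mutated.

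\begin{defi}
A matrix that covers $B$ is an \emph{unfolding} of $B$ if every sequence is admissible.
\end{defi}

\begin{remark}\label{rem:dual}
The column sums of the blocks of $\wt B$ are the entries of $B^\vee:=-B^{\mathrm T}$. So in the terminology of \cite[Section 4]{FeShTu} and \cite[Section 14]{LZ}, $\wt B$ is a global unfolding of $B^\vee$. We use row sums because they are the ranks of the bimodules.
\end{remark}

\section{The amalgam of a family of factorizations}\label{sec:amalgam}

Let $M$ be a matrix whose rows and columns are indexed by weighted sets. Define $M\sh$ by $m\sh_{ji}=d_im_{ij}/d_j$, so that $(MN)\sh=N\sh M\sh$ and $B\sh=-B$. We call $M$ \emph{valued} if both $M$ and $M\sh$ have non-negative integer entries. The submatrix of $B$ with rows in $I$ and columns in $J$ is denoted $b(I,J)$.

\begin{defi}
Let $P$ and $S$ be disjoint finite weighted sets and $A$ a valued $P\times S$ matrix. A \emph{factorization} of $A$ consists of a finite weighted set $V$, a valued $P\times V$ matrix $X$ without zero columns, and a valued $V\times S$ matrix $Y$ without zero rows, such that $A=XY$.

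The \emph{amalgam} of factorizations $(V_l,X_l,Y_l)$, $1\leq l\leq r$, is the matrix $B=-B\sh$ on the set $P\sqcup S\sqcup V_1\sqcup\dots\sqcup V_r$ whose diagonal blocks are zero and whose other blocks are given by
$$
b(P,S)=A,\qquad b(S,V_l)=Y_l\sh,\qquad b(V_l,P)=X_l\sh,\qquad b(V_l,V_m)=Y_lA\sh X_m\quad(l<m).
$$
\end{defi}

Mutating at all the elements of $V_l$ gives a matrix $B'$ with
\begin{equation}\label{eq:mutV}
b'(P,S)=0,\qquad b'(P,V_l)=X_l,\qquad b'(V_l,S)=Y_l.
\end{equation}
When all weights are $1$, the block $b(V_l,V_m)$ has one arrow for each path $V_m\to P\to S\to V_l$. These arrows keep different factorizations from interacting, in the sense of the next theorem, which is proved in Section \ref{sec:proof}.

\begin{thm}\label{thm:amalgam}
\begin{enumerate}
\item Every amalgam has a reddening sequence.
\item Let $\wt B$ be an amalgam with all weights equal to $1$. Suppose that a finite group $\Gamma$ acts on each of the sets $P,S,V_1,\dots,V_r$, preserving $A$ and all the $X_l$ and $Y_l$. Then $\wt B$, with its partition into $\Gamma$-orbits, is an unfolding of the matrix that it covers.
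\end{enumerate}
\end{thm}

\begin{defi}
A local species realizing an amalgam is \emph{factorizable} if for each $l$ there are local algebras $R'_v$, $R_p$-$R'_v$-bimodules $\XX_{pv}$ and $R'_v$-$R_s$-bimodules $\YY_{vs}$ (for $p\in P$, $v\in V_l$, $s\in S$) such that
\begin{equation}\label{eq:fact}
M_{ps}\cong\bigoplus_{v\in V_l}\XX_{pv}\otimes_{R'_v}\YY_{vs}\qquad\text{for all }p\text{ and }s.
\end{equation}
These bimodules are required to be free on both sides, with left ranks given by $X_l,Y_l$ and right ranks given by $X_l\sh,Y_l\sh$.
\end{defi}

\begin{prop}\label{prop:fact}
Let $B$ be an amalgam. The species of a non-degenerate SP realizing $B$ is factorizable, and so is the local species of a categorification of $B$.
\end{prop}

\begin{proof}
Fix $l$ and put $V=V_l$. Given a non-degenerate SP, mutate at the elements $v\in V$ one after another. They are pairwise non-adjacent, so the premutation at $v$ creates the bimodule $M_{sv}\otimes M_{vp}$ from $s$ to $p$. The $(p,s)$ entry of the matrix stays non-negative. By 2-acyclicity, the whole new bimodule therefore lies in the trivial part, together with a direct summand of $M_{ps}$ dual to it. By \eqref{eq:mutV}, nothing is left of $M_{ps}$ at the end. Thus $M_{ps}\cong\bigoplus_vM_{vp}^*\otimes M_{sv}^*$.

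Given a categorification, let $T'$ be the mutation of $T$ at the elements of $V$, and let $(R'_i,M'_{ij})$ be its local species. Fix $p$ and $s$, and put $J=\{p,s\}\cup V$ and $e=e_p+e_s$. Let $\Lambda_J$ and $\Lambda'_J$ be the quotient algebras attached to $T$ and $T'$. These objects have the same summands outside $V$, so $e\Lambda_Je=e\Lambda'_Je$.

By Lemma \ref{lem:local} and \eqref{eq:mutV}, the arrows of $\Lambda'_J$ other than loops go from $p$ to $V$ or from $V$ to $s$. It follows that $e_s\Lambda'_Je_p=0$, that $e_i\Lambda'_Je_i=R'_i$ for $i\in J$, and that multiplication gives a surjection of bimodules
\begin{equation}\label{eq:surj}
\bigoplus_{v\in V}M'_{pv}\otimes_{R'_v}M'_{vs}\longrightarrow e_p\Lambda'_Je_s.
\end{equation}
The arrows of $\Lambda_J$ other than loops have the form $p\to s\to v\to p$. A path that has both ends in $\{p,s\}$ and meets $V$ thus contains a subpath from $s$ to $p$, and so it vanishes. Hence $\Lambda_{\{p,s\}}=e\Lambda_Je=e\Lambda'_Je$. In particular $R_p=R'_p$, $R_s=R'_s$, and the target of \eqref{eq:surj} is $M_{ps}$. Both sides of \eqref{eq:surj} are free of rank $a_{ps}$ over $R_p$, so the map is bijective.
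\end{proof}

\begin{ex}
Let $P$ and $S$ be singletons of weight $2$, and let $A=(2)$. Factor $A$ as $1\cdot2$ through one index of weight $1$, and as $1\cdot1+1\cdot1$ through two indices of weight $2$. A realization of the amalgam must contain a bimodule that factors through a subalgebra of index $2$ and is also a sum of two invertible bimodules. An example is $\C\otimes_\R\C\cong\C\oplus\overline{\C}$. In the next section we prescribe the ratio of the two summands by a word in a group.
\end{ex}

\section{The matrix of a finitely presented group}\label{sec:matrix}

Let $G$ be a finitely presented group, $H$ a finite group of order $n\geq2$, and $\eta:H\to G$ a homomorphism, given by words in the generators. We do not assume that $\eta$ is injective.

By a \emph{square complex} we mean a finite connected simple bipartite graph with 2-cells attached along some of its 4-cycles, called \emph{squares}. Its two classes of vertices are called \emph{sources} and \emph{sinks}.

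\begin{lemma}\label{lem:complex}
One can compute a square complex $\Delta$, a source $p$, a sink $s$ not adjacent to $p$, and paths $\gamma_h=(p,s_h,p_h,s)$ for $h\in H$, with the following properties. The vertices $s_h$ and $p_h$ are pairwise distinct, and there is an isomorphism $\pi_1(\Delta,p)\cong G$ that sends $\gamma_h\gamma_1^{-1}$ to $\eta(h)$.
\end{lemma}

\begin{proof}
Take a finite 2-dimensional simplicial complex with fundamental group $G$, obtained from the presentation in the usual way. Let its vertices and the barycenters of its triangles be the sources, and let the midpoints of its edges be the sinks. Joining each barycenter to the three midpoints around it cuts each triangle into three squares. Choose non-adjacent $p$ and $s$, and choose edge paths from $p$ to $s$ in the required homotopy classes.

Let $x_0,\dots,x_m$ be one of these paths, so that $m\geq3$ is odd. Add new vertices $y_0,\dots,y_m$, edges $x_iy_i$ and $y_iy_{i+1}$, and squares $x_ix_{i+1}y_{i+1}y_i$. Then, for $i=1,3,\dots,m-2$, add the edge $y_0y_{i+2}$ and the square $y_0y_iy_{i+1}y_{i+2}$. The new square complex collapses onto the old one, and the path $(x_0,y_0,y_m,x_m)$ is homotopic to the given path. Do this for each $h$.
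\end{proof}

Fix these data for $\eta$. Fix also the corresponding data $\Delta',p',s',\gamma'_h$ for the homomorphism from $H$ to the trivial group. Let $P$ and $S$ be the sets of sources and sinks of $\Delta\sqcup\Delta'$. Give weight $n$ to the vertices of $\Delta$ and weight $1$ to those of $\Delta'$. Define a valued matrix $A$ by
$$
a_{xy}=1\ \text{ for each edge }xy\text{ of }\Delta\sqcup\Delta',\qquad a_{ps}=a_{p's'}=n,\qquad a_{ps'}=1,
$$
all other entries being zero. We use the following factorizations of $A$. For each one we list some \emph{special} indices $v$, with the non-zero entries of $X$ and $Y$ that involve them.
\begin{enumerate}
\item[(I)] One factorization for each square, say with sources $x,x'$ and sinks $y,y'$. It has one special index, of the same weight as $x$, with $X_{xv}=X_{x'v}=Y_{vy}=Y_{vy'}=1$.
\item[(II)] One factorization with special indices $v_h$ of weight $n$, for $h\in H$, where
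$$X_{pv_h}=X_{p_hv_h}=Y_{v_hs_h}=Y_{v_hs}=1;$$
and the analogous factorization for $\Delta'$, with indices of weight $1$.
\item[(III)] One factorization with a special index of weight $1$, where $X_{pv}=Y_{vs'}=1$ and $Y_{vs}=n$.
\item[(IV)] One factorization with a special index of weight $n$, where $X_{pv}=Y_{vs'}=1$ and $X_{p'v}=n$.
\end{enumerate}
In each case the special indices account fully for some entries of $A$ and contribute nothing to the others. For each remaining non-zero entry $a_{xy}$ we add an index $v$ of weight $d_x$, with $X_{xv}=1$ and $Y_{vy}=a_{xy}$.

\begin{defi}
The matrix $B(G,\eta)$ is the amalgam of these factorizations, taken in any order.
\end{defi}

Its weights lie in $\{1,n\}$. The factorizations (I) express the cocycle condition, (II) and (III) tie $\eta$ to an extension of degree $n$, and (IV) will exclude quaternionic solutions when $n=2$.

\section{The species with potential of a cocycle}\label{sec:exist}

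\begin{prop}\label{prop:unfold}
Let $\psi:G\to\Gamma$ be a homomorphism to a finite group such that $\psi\eta$ is injective, and identify $H$ with its image. Then $B(G,\eta)$ has a $\Gamma$-invariant unfolding with a reddening sequence, in which $\Omega_i=\Gamma$ if $d_i=n$ and $\Omega_i=\Gamma/H$ if $d_i=1$.
\end{prop}

\begin{proof}
The group $\Gamma$ acts on these sets on the left. Let $\rho_g$ be the permutation matrix of right multiplication by $g$ on $\Gamma$, so that $\rho_g\rho_{g'}=\rho_{gg'}$. Let $\Theta$ be the $\Gamma\times\Gamma/H$ matrix of the projection. These matrices are $\Gamma$-invariant, and
$$
\Theta\Theta^{\mathrm T}=\sum_{h\in H}\rho_h,\qquad \Theta^{\mathrm T}\Theta=n\cdot1.
$$
Orient the edges of $\Delta$ from sources to sinks. Represent $\psi$ by a $\Gamma$-valued 1-cocycle $\xi$ that is trivial on a spanning tree containing $\gamma_1$. The product of $\xi$ along $\gamma_h$ is then $h$. Define $\wt A$ by its blocks. Put $\wt A_{xy}=\rho_{\xi(xy)}$ for the edges of $\Delta$ and $\wt A_{xy}=1$ for the edges of $\Delta'$, and put
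$$
\wt A_{ps}=\sum_{h\in H}\rho_h,\qquad\wt A_{p's'}=n\cdot1,\qquad\wt A_{ps'}=\Theta.
$$
Each of our factorizations lifts to a factorization of $\wt A$, as follows:
$$
\begin{array}{lllll}
\text{(I)}&\wt X_{xv}=\wt A_{xy},&\wt X_{x'v}=\wt A_{x'y},&\wt Y_{vy}=1,&\wt Y_{vy'}=\wt A_{xy}^{-1}\wt A_{xy'};\\[2pt]
\text{(II)}&\wt X_{pv_h}=\wt A_{ps_h},&\wt X_{p_hv_h}=\wt A_{p_hs_h},&\wt Y_{v_hs_h}=1,&\wt Y_{v_hs}=\wt A_{p_hs_h}^{-1}\wt A_{p_hs};\\[2pt]
\text{(III)}&\wt X_{pv}=\Theta,&&\wt Y_{vs'}=1,&\wt Y_{vs}=\Theta^{\mathrm T};\\[2pt]
\text{(IV)}&\wt X_{pv}=1,&\wt X_{p'v}=\Theta^{\mathrm T},&\wt Y_{vs'}=\Theta.&
\end{array}
$$
In (I) the block $(x',y')$ is correct by the cocycle condition. In (II) the index $v_h$ contributes $\rho_h$ to the block $(p,s)$; the formulas for $\Delta'$ are the same. For a non-special index take $\wt X_{xv}=1$ and $\wt Y_{vy}=\wt A_{xy}$.

Passing from a $\Gamma$-invariant matrix to the row sums of its blocks respects products. It takes transposition to $\sharp$, because $|\Omega_i|$ is proportional to $d_i$. So the amalgam of the lifted factorizations covers $B(G,\eta)$, and Theorem \ref{thm:amalgam} applies.
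\end{proof}

The passage from unfoldings to SPs and categories is by Galois descent. It is close to the use of group actions in \cite{Dem}, except that the group acts semilinearly, which allows a generic potential to be invariant.

\begin{prop}\label{prop:descent}
Let $\wt B$ be an unfolding of $B$ that has a reddening sequence and is invariant under a finite group $\Gamma$ with orbits $\Omega_i\cong\Gamma/\Gamma_i$. Let $\kk$ be an uncountable field of characteristic zero and $L/\kk$ a Galois extension with group $\Gamma$. Then $B$ is realized over $\kk$ by a non-degenerate SP with $R_i=L^{\Gamma_i}$, and $B$ has a categorification over $\kk$.
\end{prop}

\begin{proof}
Let $Q$ be the quiver with arrows $(\alpha,\beta,m):\alpha\to\beta$ for $1\leq m\leq\wt b_{\alpha\beta}$. The group $\Gamma$ acts on $Q$ and on $L$, hence semilinearly on the complete path algebra of $Q$ over $L$. The invariants of degrees $0$ and $1$ form a species with $R_i=L^{\Gamma_i}$. It realizes $B$, since $\dim_\kk M_{ij}$ is the number of arrows from $\Omega_i$ to $\Omega_j$.

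\emph{The potential.} By \cite[Corollary 7.4]{DWZ}, there are countably many non-zero polynomial functions on the space of potentials on $Q$ whose non-vanishing implies non-degeneracy. In each degree the invariant potentials are a $\kk$-form of this space, so none of these functions vanishes identically on them. As $\kk$ is uncountable, we can choose the coordinates one at a time and obtain an invariant non-degenerate potential $\Phi$. It is a potential on our species.

Extension of scalars to $L$ takes the premutation at $k$ to the composite of the premutations at the pairwise non-adjacent vertices of $\Omega_k$. It takes reduced and trivial SPs to reduced and trivial quivers with potential. By the uniqueness of reduced parts \cite[Theorem 4.6]{DWZ}, it therefore takes the mutation at $k$ to the composite mutation at $\Omega_k$. Since $\Phi$ is non-degenerate and $\wt B$ is an unfolding, all the quivers obtained in this way are given by matrices that are coherent at every index. So all the iterated mutations of our SP are 2-acyclic.

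\emph{The category.} A quiver with a non-degenerate potential and a reddening sequence has a finite-dimensional Jacobian algebra \cite{BDP,Kel}. (This can be checked over $\C$, since $\Phi$ is defined over a countable field.) Let $\Gin$ be the complete Ginzburg dg algebra of $(Q,\Phi)$. By \cite{Ami,KY}, the category $\CC_L=\operatorname{per}\Gin/\mathcal D_{\mathrm{fd}}\Gin$ is a categorification of $\wt B$ over $L$.

The action of $\Gamma$ extends to $\Gin$, and $\Gin=\Gin^\Gamma\otimes_\kk L$. Extension and restriction of scalars are adjoint, they preserve perfect objects and objects with finite-dimensional homology, and each $\Gin^\Gamma$-module is a summand of its extension. In particular $\mathcal D_{\mathrm{fd}}\Gin^\Gamma\subseteq\operatorname{per}\Gin^\Gamma$. Let $\CC$ be the idempotent completion of the quotient, which is triangulated by \cite{BS}. We obtain a triangle functor $\CC\to\CC_L$, $M\mapsto M_L$, with
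$$
\Hom_{\CC_L}(M_L,N_L)=\Hom_\CC(M,N)\otimes_\kk L.
$$
So $\CC$ is Hom-finite and Krull-Schmidt, and $T=\Gin^\Gamma$ is rigid. If $\Hom(T,M[1])=0$, then $M_L\in\add T_L$, and restricting scalars gives $M\in\add T$. Thus $T$ is cluster-tilting.

Composing the Calabi-Yau pairing of $\CC_L$ with a linear form $\lambda:L\to\kk$ gives natural pairings $\Hom_\CC(M,N)\times\Hom_\CC(N,M[2])\to\kk$. For fixed $M$ and $N$ the determinant of this pairing is a polynomial in $\lambda$. It is not zero, because it does not vanish at the $L$-valued point $\lambda=\mathrm{id}_L$. Choose $\lambda$ so that the countably many pairings with $M=T[a]$ and $N=T[b]$ are non-degenerate. Since $T$ generates $\CC$ as a thick subcategory, the five lemma shows that all the pairings are non-degenerate. So $\CC$ is 2-Calabi-Yau.

Finally, the radical commutes with separable extension of scalars, so $M\mapsto M_L$ preserves minimal approximations. Write $(T_i)_L=\bigoplus_{\alpha\in\Omega_i}\wt T_\alpha$. As there are no arrows inside $\Omega_k$, each exchange triangle of $T_k$ extends to the direct sum of the exchange triangles of the $\wt T_\kappa$, $\kappa\in\Omega_k$. For $\alpha\in\Omega_i$, the object $\wt T_\alpha$ occurs in the middle term of this sum $\sum_\kappa[\pm\wt b_{\alpha\kappa}]_+=[\pm b_{ik}]_+$ times. So the approximations of $T_k$ have the required form, and the mutation of $T$ at $k$ extends to the mutation of $T_L$ at $\Omega_k$. Since $\wt B$ is an unfolding, this argument can be iterated.
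\end{proof}

\section{The monodromy of a realization}\label{sec:monodromy}

A bimodule over local algebras that is free of rank one on both sides is given by an isomorphism between the two algebras, so it is invertible. For a local algebra $R$, the isomorphism classes of such $R$-$R$-bimodules form a group under the tensor product. We identify it with the group $\Out(R)$ of $\kk$-algebra automorphisms modulo inner ones.

\begin{prop}\label{prop:mono}
Consider a factorizable local species realizing $B(G,\eta)$. Put $R=R_p$, $E=R_{s'}$ and $\XX=M_{ps'}$. Then there are a homomorphism $\varphi:G\to\Out(R)$ and $E$-$R$-bimodules $\YY,\YY'$, both free of rank one over $R$, such that
\begin{equation}\label{eq:two}
\XX\otimes_E\YY\cong\bigoplus_{h\in H}\varphi\eta(h)\qquad\text{and}\qquad\YY'\otimes_R\XX\cong E^{\oplus n}.
\end{equation}
\end{prop}

\begin{proof}
We write tensor products by juxtaposition. The bimodule $M_{xy}$ of an edge is invertible. For a path $\gamma$ in $\Delta$ or $\Delta'$, let $M(\gamma)$ be the product along $\gamma$ of these bimodules, inverted when $\gamma$ goes from a sink to a source. We apply \eqref{eq:fact} to each type of factorization.

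By (I), the four edges of a square carry the bimodules $\XX_{xv}\YY_{vy}$, $\XX_{x'v}\YY_{vy}$, $\XX_{x'v}\YY_{vy'}$ and $\XX_{xv}\YY_{vy'}$, all of whose factors are invertible. So the product around the square is trivial, and $M(\gamma)$ depends only on the homotopy class of $\gamma$. This defines $\varphi$. It also shows that all the $M(\gamma'_h)$ are isomorphic.

By (II), $M(\gamma_h)=M_{ps_h}M_{p_hs_h}^{-1}M_{p_hs}\cong\XX_{pv_h}\YY_{v_hs}$, and likewise in $\Delta'$. Hence
$$
M_{ps}\cong\bigoplus_{h\in H}M(\gamma_h)\cong\bigoplus_{h\in H}\varphi\eta(h)\,M(\gamma_1),\qquad M_{p's'}\cong M(\gamma'_1)^{\oplus n}.
$$

By (III), $\XX\cong\XX_{pv}\YY_{vs'}$ and $M_{ps}\cong\XX_{pv}\YY_{vs}$, with $\YY_{vs'}$ invertible. Put $\YY=\YY_{vs'}^{-1}\YY_{vs}M(\gamma_1)^{-1}$.

By (IV), $\XX\cong\XX_{pv}\YY_{vs'}$ and $M_{p's'}\cong\XX_{p'v}\YY_{vs'}$, now with $\XX_{pv}$ invertible. Put $\YY'=M(\gamma'_1)^{-1}\XX_{p'v}\XX_{pv}^{-1}$.
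\end{proof}

\begin{lemma}\label{lem:nontrivial}
If $n=2$, then the homomorphism $\varphi\eta$ of Proposition \ref{prop:mono} is non-trivial.
\end{lemma}

\begin{proof}
The bimodule $\XX$ is free of rank one over $R$ and of rank two over $E$. So we may identify $\XX$ with $R$, and $E$ with a subalgebra of $R$. By \eqref{eq:two}, $\YY'$ has a right $E$-basis $y_1,y_2$ such that $ay_i=y_ia$ for all $a\in E$. Since $R$ is local and $\YY'$ is free of rank one over $R$, one of these elements, say $y_1$, is an $R$-basis of $\YY'$. Write $y_2=y_1c$ with $c\in R$. Then $R=E\oplus cE$, and for $a\in E$ we have
$$
y_1ac=ay_2=y_2a=y_1ca.
$$
Thus $c$ commutes with $E$, and therefore $c$ is central in $R$.

If $\varphi\eta$ were trivial, then $\XX\otimes_E\YY$ would be isomorphic to $R\oplus R$, on which $c$ acts in the same way from both sides. This would give $c\otimes y=1\otimes yc$ for all $y\in\YY$. But $\XX\otimes_E\YY=(1\otimes\YY)\oplus(c\otimes\YY)$, where both summands are copies of $\YY\neq0$. This is a contradiction.
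\end{proof}

\begin{remark}
The second isomorphism in \eqref{eq:two} is needed here. If $R$ is the algebra of real quaternions and $E=\C$, then $R\otimes_ER\cong R\oplus R$.
\end{remark}

\section{Undecidability and the inverse Galois problem}\label{sec:main}

For $t\in G$ with $t^2=1$, we write $B(G,t)$ for $B(G,\eta)$, where $\eta:\Z/2\Z\to G$ sends the generator to $t$. This matrix is computable from the presentation of $G$ and a word for $t$. Its weights lie in $\{1,2\}$, and it has a reddening sequence by Theorem \ref{thm:amalgam}.

\begin{thm}\label{thm:main}
Let $G$ be a finitely presented group and let $t\in G$ satisfy $t^2=1$. The following statements are equivalent:
\begin{enumerate}
\item[(a)] $t$ has non-trivial image in some finite quotient of $G$;
\item[(b)] $B(G,t)$ has an unfolding;
\item[(c)] $B(G,t)$ is realized by a non-degenerate SP over some perfect field;
\item[(d)] $B(G,t)$ has a categorification over some field.
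\end{enumerate}
When they hold, the field in {\rm(c)} and {\rm(d)} can be taken to be $\C(x)$.
\end{thm}

\begin{proof}
Every finite group is a Galois group over $\C(x)$, by Riemann's existence theorem. So (a) implies all the other assertions, by Propositions \ref{prop:unfold} and \ref{prop:descent}.

Assume (c) or (d). Propositions \ref{prop:fact} and \ref{prop:mono} and Lemma \ref{lem:nontrivial} give a finite-dimensional algebra $R$ and a homomorphism $\varphi:G\to\Out(R)$ with $\varphi(t)\neq1$. By the Noether-Deuring theorem, $\Out(R)$ embeds in the outer automorphism group of $R\otimes_\kk\overline\kk$. The latter is the quotient of an affine algebraic group by a closed normal subgroup, so it is linear. By Malcev's theorem \cite{Mal}, the finitely generated linear group $\varphi(G)$ is residually finite. This gives (a).

Assume (b), and let $\wt A$, $\wt X_l$ and $\wt Y_l$ be the blocks of the unfolding that lie over $b(P,S)$, $-b(P,V_l)$ and $-b(V_l,S)$. After mutating at $V_l$, the blocks over $b(P,S)$ vanish, by \eqref{eq:mutV} and coherence. So $\wt A=\wt X_l\wt Y_l$. A non-negative integer matrix whose row and column sums are all $1$ is a permutation matrix. Arguing with (I) and (II) as in Proposition \ref{prop:mono}, we obtain a representation $\varphi$ of $G$ by permutation matrices on $\Omega_p$, such that $\wt A_{ps}$ is the product of $1+\varphi(t)$ and a permutation matrix. By (III), the rank of $\wt A_{ps}$ is at most $|\Omega_v|=|\Omega_p|/2$. Hence $\varphi(t)\neq1$, which gives (a).
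\end{proof}

\begin{coro}\label{coro:undec}
No algorithm decides whether a given skew-symmetrizable matrix is realized by a non-degenerate SP. The same is true for the existence of a categorification and for the existence of an unfolding. All three problems remain undecidable for matrices that have a reddening sequence and weights in $\{1,2\}$.
\end{coro}

\begin{proof}
By Slobodskoi's theorem \cite{Slo}, in the form given in \cite[Theorem 2.1]{BW}, there is a finitely presented group $G_0$ for which no algorithm decides whether a word $w$ has non-trivial image in some finite quotient. Put
$$
G_w=\langle\, G_0,z\mid z^2,\ [z,wzw^{-1}]\,\rangle,\qquad t_w=z\cdot wzw^{-1}.
$$
Then $t_w^2=1$. If $w$ is trivial in every finite quotient of $G_0$, then $t_w$ is trivial in every finite quotient of $G_w$. Suppose instead that $w$ is non-trivial in a finite quotient $\Gamma_0$. Map $G_w$ to the wreath product $(\Z/2\Z)^{\Gamma_0}\rtimes\Gamma_0$ by sending $z$ to the indicator function of $1\in\Gamma_0$. The image of $t_w$ is the indicator function of $\{1,w\}$, which is non-trivial. Now apply Theorem \ref{thm:main} to the matrices $B(G_w,t_w)$.
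\end{proof}

The next two results show which Galois groups are needed to realize the matrices that can be realized.

\begin{coro}
Let $G$ be a non-abelian finite simple group and $t\in G$ an involution. Then $B(G,t)$ is realized by a non-degenerate SP over $\C(x)$, but not over any finite field, over $\R$, over any $p$-adic field, or over $\C(\!(x)\!)$.
\end{coro}

\begin{proof}
The first claim follows from Theorem \ref{thm:main}. In any non-degenerate SP realizing $B(G,t)$, the homomorphism $\varphi$ is injective, by Lemma \ref{lem:nontrivial} and the simplicity of $G$. By the Skolem-Noether theorem, $G$ then acts faithfully on the center of the division algebra $R$, which is a finite extension of $\kk$. This is impossible for the fields listed, since their absolute Galois groups are prosolvable.
\end{proof}

\begin{thm}\label{thm:galois}
Let $H$ be a finite group of order $n\geq2$ and $\kk$ an uncountable field of characteristic zero. The matrix $B(H,\mathrm{id}_H)$ is realized over $\kk$ by a non-degenerate SP in which each $R_i$ is a field of degree $d_i$ if and only if $H$ is the Galois group of a Galois extension of $\kk$.
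\end{thm}

\begin{proof}
Given such an extension, apply Propositions \ref{prop:unfold} and \ref{prop:descent} with $\Gamma=H$. Conversely, given such an SP, we have $E=\kk$ in Proposition \ref{prop:mono}, and $R$ is a field of degree $n$. Then \eqref{eq:two} reads $R\otimes_\kk R\cong\bigoplus_h\varphi(h)$. A cyclic module over a commutative ring has no non-zero direct summand of the form $N\oplus N$, so the $\varphi(h)$ are pairwise distinct. Thus $H$ acts faithfully on $R$, and $R/\kk$ is Galois with group $H$.
\end{proof}

\begin{remark}
Let $\kk$ be a purely transcendental extension of $\Q$ of uncountable transcendence degree. By Hilbert's irreducibility theorem, $\kk$ and $\Q$ have the same finite Galois groups. So the inverse Galois problem over $\Q$ has a positive answer if and only if all the matrices $B(H,\mathrm{id}_H)$ have realizations over this field as in Theorem \ref{thm:galois}.
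\end{remark}

\section{Some problems}\label{sec:problems}

The size of $B(G,t)$ grows with the presentation and with the word $t$.

\begin{question}
Are the problems of Corollary \ref{coro:undec} undecidable for matrices of some fixed size?
\end{question}

Our argument needs a ground field with many Galois extensions.

\begin{question}
Is it decidable whether a matrix is realized by a non-degenerate SP over $\C(\!(x)\!)$?
\end{question}

Finite-dimensionality is what forces finite quotients to appear in Theorem \ref{thm:main}.

\begin{question}
Is there a theory of species with potential over division rings of infinite dimension in which $B(G,t)$ has a non-degenerate realization exactly when $t\neq1$ in $G$?
\end{question}

\section{Proof of Theorem \ref{thm:amalgam}}\label{sec:proof}

The $F$-polynomials at the end of a reddening sequence record, in degree two, the arrows of the quiver without cancellation. We will show that for an amalgam these polynomials are compatible with folding, and that this compatibility persists under mutation.

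\subsection{Recollections}
Let $B$ be skew-symmetrizable. In the cluster algebra with principal coefficients at $B$, a seed $\Sigma$ has an exchange matrix $B_\Sigma$, $c$-vectors $c_j$, $g$-vectors $g_j$ and $F$-polynomials $F_j$, with the conventions of \cite{FZ4}. Let $\mathsf C$ and $\mathsf G$ be the matrices with columns $c_j$ and $g_j$. In this section $e_j$ denotes a standard basis vector. We use the following facts.
\begin{enumerate}
\item[(F1)] The columns of $\mathsf C$ and the rows of $\mathsf G$ are sign-coherent, each $F_j$ has constant term $1$, and a cluster variable is determined by its $g$-vector \cite{GHKK}. Moreover $\mathsf G^{\mathrm T}D\mathsf C=D$ and $\mathsf GB_\Sigma=B\mathsf C$ \cite{FZ4,NZ}.
\item[(F2)] Let $\varepsilon$ be the sign of $c_k$, and let $b_{ij}$ denote the entries of $B_\Sigma$. Mutation of $\Sigma$ at $k$ gives $c'_k=-c_k$, $c'_j=c_j+[\varepsilon b_{kj}]_+c_k$ for $j\neq k$, and \cite{FZ4,NZ}
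$$
g'_k=-g_k+\sum_i[-\varepsilon b_{ik}]_+g_i,\qquad F_kF'_k=y^{[c_k]_+}\prod_iF_i^{[b_{ik}]_+}+y^{[-c_k]_+}\prod_iF_i^{[-b_{ik}]_+}.
$$
\item[(F3)] Suppose a cluster variable has $g$-vector $(u_j)$ and $F$-polynomial $F$ with respect to $B$, and $(u'_j)$ and $F'$ with respect to $\mu_k(B)$. Put $y'_k=y_k^{-1}$ and $y'_j=y_jy_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}$ for $j\neq k$. Then $u'_k=-u_k$, $u'_j=u_j+[b_{jk}]_+u_k-b_{jk}\min(u_k,0)$ for $j\neq k$, and
$$
(1+y_k)^{\min(u_k,0)}F(y)=(1+y'_k)^{\min(u'_k,0)}F'(y').
$$
See \cite[Proposition 6.8]{FZ4} together with \cite{NZ,FG}.
\end{enumerate}
A \emph{reddening sequence} is a sequence of mutations that ends at a seed with $\mathsf C\leq0$. By (F1), the columns of $\mathsf C^{-1}$ are sign-coherent. Hence both $-\mathsf C$ and its inverse are non-negative, and $-\mathsf C$ is a permutation matrix. After relabeling, the final seed therefore has $\mathsf C=\mathsf G=-1$ and exchange matrix $B$. We write $F^B_j$ for the $F$-polynomial of the cluster variable with $g$-vector $-e_j$.

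For quivers, the first assertion of the next lemma is due to Muller \cite{Mul}.

\begin{lemma}\label{lem:DTmut}
If $B$ has a reddening sequence, then so does $B'=\mu_k(B)$. With $y'$ as in {\rm(F3)}, we have $F_j^{B'}(y')=F^B_j(y)$ for $j\neq k$, and
$$
F^{B'}_k(y')\,F^B_k(y)=(1+y_k^{-1})\Big(\prod_jF^B_j(y)^{[b_{jk}]_+}+y_k\prod_jF^B_j(y)^{[-b_{jk}]_+}\Big).
$$
\end{lemma}

\begin{proof}
Mutate the final seed at $k$. By (F2), the new variable has $g$-vector $e_k-\sum_j[b_{jk}]_+e_j$, and its $F$-polynomial is the large bracket divided by $F^B_k$. By (F3), the $g$-vectors of this seed with respect to $B'$ are the vectors $-e_j$, and its $F$-polynomials are as stated.
\end{proof}

\begin{lemma}\label{lem:quad}
Up to terms of degree at least $3$, we have $F^B_j=1+y_j+\sum_i[-b_{ij}]_+y_iy_j$.
\end{lemma}

\begin{proof}
In Lemma \ref{lem:DTmut}, set all the variables other than $y=y_k$ equal to zero. For $j\neq k$, a polynomial in $y$ then equals a polynomial in $y^{-1}$, so $F^B_j$ becomes $1$. For $j=k$ we obtain $F_k^{B'}(y^{-1})F_k^B(y)=(1+y^{-1})(1+y)$. Both polynomials have constant term $1$, so $F^B_k$ becomes $1+y$. This determines all the terms that involve only one variable.

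Consider now a monomial $y_ky_l$ with $k\neq l$. We may assume that $k\neq j$. Let $y_lf(y_k)$ be the part of $F^B_j$ that is linear in $y_l$ and involves no other variable than $y_k$. Define $f'$ in the same way from $F_j^{B'}$, and put $b=b_{kl}$. By Lemma \ref{lem:DTmut},
$$
f(y)=y^{[b]_+}(1+y)^{-b}f'(y^{-1}).
$$
If $b\geq0$, then $f$ is bounded as $y\to\infty$, so it is constant. If $b<0$, then $f'(y^{-1})$ is regular at $y=0$, so $f'$ is constant. In both cases $f=f(0)(1+y)^{[-b]_+}$, and $f(0)=\delta_{lj}$ by the first paragraph.
\end{proof}

The next lemma lets us build reddening sequences in stages, much as is done for triangular extensions in \cite{CL}.

\begin{lemma}\label{lem:peel}
Let the index set of $B$ be $I\sqcup V$, and let $\Sigma$ be a seed such that
\begin{equation}\label{eq:peel}
c_i=e_i\ \ (i\in I),\qquad c_v\in-e_v+\Z^I\ \ (v\in V),\qquad B_\Sigma|_I=B|_I.
\end{equation}
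If $B|_I$ has a reddening sequence, then so does $B$. Moreover, in terms of the data of $\Sigma$,
\begin{equation}\label{eq:peelF}
F^B_v=F_v\ \ (v\in V),\qquad F^B_i=F_i^{B|_I}(z)\prod_jF_j^{m_{ji}}\ \ (i\in I),
\end{equation}
where $(m_{ji})=-\mathsf G^{-1}$ and $z_l=y_l\prod_jF_j^{(B_\Sigma)_{jl}}$ for $l\in I$.
\end{lemma}

\begin{proof}
By (F1) and \eqref{eq:peel} we have $g_v=-e_v$ for $v\in V$. Apply to $\Sigma$ a reddening sequence of $B|_I$. By (F2), the $c$-vectors indexed by $I$ evolve as they do for $B|_I$, so after relabeling they end as the $-e_i$. Each $c_v$ stays in $-e_v+\Z^I$, so it is negative by sign-coherence. We have obtained a reddening sequence of $B$.

With respect to $\Sigma$, the final cluster variable indexed by $i\in I$ has $F$-polynomial $F_i^{B|_I}$. Apply the separation formula \cite[Corollary 6.3]{FZ4} at $\Sigma$. Its denominator is $1$, because $c_l=e_l$ for $l\in I$. So this variable is $F_i^{B|_I}(\widehat y_\Sigma)$ times a Laurent monomial in the cluster of $\Sigma$. The variable has degree $-e_i$, so the exponent vector of the monomial is $-\mathsf G^{-1}e_i$. Setting the initial cluster variables equal to $1$ gives \eqref{eq:peelF}.
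\end{proof}

\subsection{Folding}
Suppose that $\wt B$ covers $B$, and recall the matrix $B^\vee$ from Remark \ref{rem:dual}. Let $\pi$ denote both the substitution $y_\alpha\mapsto y_i$ and the linear map $e_\alpha\mapsto e_i$, where $\alpha\in\Omega_i$. If $\wt B$ is coherent at $k$, then
\begin{equation}\label{eq:sums}
\sum_{\alpha\in\Omega_i}[\pm\wt b_{\alpha\kappa}]_+=[\pm b^\vee_{ik}]_+\quad(\kappa\in\Omega_k),\qquad
\sum_{\kappa\in\Omega_k}[\pm\wt b_{\kappa\beta}]_+=[\pm b^\vee_{kj}]_+\quad(\beta\in\Omega_j).
\end{equation}
Along an admissible sequence, the seeds of $\wt B$ and of $B^\vee$ are related by
\begin{equation}\label{eq:fold}
\pi(c_\beta)=c_j,\qquad\pi(g_\beta)=g_j,\qquad\pi(F_\beta)=F_j\qquad(\beta\in\Omega_j).
\end{equation}
This is the usual folding of seeds, see \cite[Section 4.4]{FWZ}. It follows by induction from (F2) and \eqref{eq:sums}, since the first equality forces every $c_\kappa$ with $\kappa\in\Omega_k$ to have the sign of $c_k$.

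Call the pair $(\wt B,B)$ \emph{compatible} if $\wt B$ and $B^\vee$ have reddening sequences and $\pi(F^{\wt B}_\beta)=F_j^{B^\vee}$ for all $j$ and all $\beta\in\Omega_j$.

\begin{lemma}\label{lem:compat}
If $(\wt B,B)$ is compatible, then $\wt B$ is an unfolding of $B$.
\end{lemma}

\begin{proof}
Comparing terms of degree two by means of Lemma \ref{lem:quad}, we find that
$$
\sum_{\alpha\in\Omega_i}[-\wt b_{\alpha\beta}]_+=[-b^\vee_{ij}]_+=\Big[-\sum_{\alpha\in\Omega_i}\wt b_{\alpha\beta}\Big]_+\qquad\text{for all }i,j\text{ and }\beta\in\Omega_j.
$$
So every non-zero entry of the block $\Omega_i\times\Omega_j$ has the sign of $b^\vee_{ij}$. Thus $\wt B$ is coherent at every index $k$.

It remains to show that mutation at $k$ gives a compatible pair again. Apply Lemma \ref{lem:DTmut} to $\wt B$ at the elements $\kappa\in\Omega_k$ in turn. They are pairwise non-adjacent, so each step leaves unchanged the variable $y_\kappa$, the column of the matrix, and the polynomials that enter the formula for any other $\kappa$. Hence the formulas of that lemma hold for all $\kappa$ at once, with $y'$ the composite substitution. By \eqref{eq:sums}, $\pi$ takes this substitution and these formulas to those for $B^\vee$ and $k$. So the mutated pair is compatible.
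\end{proof}

\subsection{Removing one factorization}

\begin{lemma}\label{lem:seven}
Let $B$ be an amalgam of $r\geq1$ factorizations, and put $V=V_r$. Mutate at all the elements of the sets
$$
V,\ S,\ V,\ P,\ V,\ P,\ S,
$$
in this order. At each step the set being mutated has zero diagonal block, and each block joining it to one of $P,S,V_1,\dots,V_r$ has constant sign. The final seed satisfies \eqref{eq:peel}, with $I$ the complement of $V$.
\end{lemma}

\begin{proof}
Put $X=X_r$, $Y=Y_r$ and $W=V_1\sqcup\dots\sqcup V_{r-1}$. Let $U$ be the $P\times W$ matrix with blocks $X_l$, and $Z$ the $W\times S$ matrix with blocks $Y_l$, for $l<r$. Define
$$
K=AZ\sh-U,\qquad Y'=X\sh A-Y,\qquad N=X\sh AZ\sh,\qquad N_1=N+YZ\sh,\qquad N_2=N_1-X\sh K.
$$
All these matrices are non-negative. Indeed, the blocks of $K$ are the matrices $X_l(Y_lY_l\sh-1)$, and $Y'=(X\sh X-1)Y$. The diagonal entries of $Y_lY_l\sh$ and $X\sh X$ are at least $1$, because $Y_l$ has no zero rows and $X$ has no zero columns. Also $N_2=X\sh U+YZ\sh$.

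Mutation at a set $J$ with zero diagonal block negates the blocks that involve $J$, and adds
$$
[b(J_1,J)]_+[b(J,J_2)]_+-[-b(J_1,J)]_+[-b(J,J_2)]_+
$$
to each other block $b(J_1,J_2)$. Using $A=XY$, we obtain the following blocks after each step.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccccc}
&b(P,S)&b(P,V)&b(V,S)&b(V,W)&b(P,W)&b(S,W)\\\hline
\text{start}&A&-X&-Y&-N&-U&Z\sh\\
V&0&X&Y&N&-U-XN&Z\sh\\
S&0&X&-Y&N_1&-U-XN&-Z\sh\\
V&0&-X&Y&-N_1&K&Y\sh N_1-Z\sh\\
P&0&X&Y&-N_2&-K&Y\sh N_1-Z\sh\\
V&A&-X&-Y&N_2&-K&A\sh K-Z\sh\\
P&-A&X&Y'&N_2&K&-Z\sh\\
S&A&X-A(Y')\sh&-Y'&N_2&-U&Z\sh
\end{array}
$$
In each row, the three blocks that involve the next set to be mutated have constant sign. Consequently the diagonal blocks of $P$, $S$, $V$ and $W$ never change. Comparing the first and last rows gives $B_\Sigma|_I=B|_I$.

Let $c_J$ be the matrix of the $c$-vectors indexed by $J$, and $e_J$ its initial value. By (F2), mutation at $J$ with sign $\varepsilon$ adds $c_J[\varepsilon b(J,J')]_+$ to $c_{J'}$. This gives:
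$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccc}
&c_P&c_S&c_V&c_W\\\hline
V&e_P+e_VX\sh&e_S&-e_V&e_W\\
S&e_P+e_VX\sh&-e_S&-e_V&e_W+e_SZ\sh\\
V&e_P&-e_S-e_VY&e_V&e_W+e_SZ\sh\\
P&-e_P&-e_S-e_VY&e_V&e_W+e_SZ\sh+e_PK\\
V&-e_P&-e_S&-e_V&e_W+e_SZ\sh+e_PK\\
P&e_P&-e_S&-e_V-e_PX&e_W+e_SZ\sh\\
S&e_P&e_S&-e_V-e_PX-e_S(Y')\sh&e_W
\end{array}
$$
The last row is the remaining part of \eqref{eq:peel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:amalgam}]
We use induction on $r$. In the situation of (2), let $B$ be the matrix covered by $\wt B$. By Lemma \ref{lem:compat}, it suffices to prove that $(\wt B,B)$ is compatible.

If $r=0$, mutating at $S$ and then at $P$ is a reddening sequence. In the situation of (2) this sequence is admissible, and \eqref{eq:fold} shows that the pair is compatible.

Let $r\geq1$. The restriction of the amalgam to the complement $I$ of $V_r$ is the amalgam of the first $r-1$ factorizations. So (1) follows from Lemmas \ref{lem:peel} and \ref{lem:seven}.

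In the situation of (2), the sequence of Lemma \ref{lem:seven} is admissible. By \eqref{eq:fold}, its final seed satisfies \eqref{eq:peel} for $B^\vee$ as well as for $\wt B$. The restricted pair is compatible by induction, so Lemma \ref{lem:peel} applies to both matrices. We compare the two instances of \eqref{eq:peelF}. By \eqref{eq:fold}, $\pi$ takes the $F$-polynomials of the final seed of $\wt B$ to those of $B^\vee$, and it intertwines the two matrices $\mathsf G$, hence also their inverses. Since the final exchange matrices are related by column sums, $\pi$ takes each $z_\beta$ to $z_l$, where $\beta\in\Omega_l$. By induction it matches the polynomials of the restricted matrices. Hence $\pi(F^{\wt B}_\beta)=F^{B^\vee}_j$ for all $j$ and all $\beta\in\Omega_j$, as required.
\end{proof}

\end{document}
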